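\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dP}{\mathfrak{p}}
\newcommand{\dm}{\mathfrak{m}}
\newcommand{\dn}{\mathfrak{n}}
\newcommand{\dc}{\mathfrak{c}}
\newcommand{\dg}{\mathfrak{g}}
\newcommand{\dr}{\mathfrak{r}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
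\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\ord}{\mathrm{ord}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\loc}{loc}

\title[Triple products modulo $p$]{Triple products modulo $p$ and the Birch and Swinnerton-Dyer conjecture over totally real number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a modular elliptic curve without complex multiplication over a totally real field $F\neq\Q$, and let $\rho$ be the tensor product of two irreducible totally odd two-dimensional Artin representations with inverse determinants. We prove that if $L(E,\rho,1)\neq0$, then no constituent of $\rho$ occurs in the Mordell--Weil group of $E$. This extends a theorem of Darmon and Rotger from $\Q$ to every totally real field.
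\end{abstract}

\maketitle

\section{Introduction}

A principal reason to construct triple product $p$-adic $L$-functions is the equivariant Birch and Swinnerton-Dyer conjecture. In rank $0$ it predicts that an Artin representation $\rho$ with $L(E,\rho,1)\neq0$ does not contribute to the Mordell--Weil group of the elliptic curve $E$. Over $\Q$ this was proved for Dirichlet characters by Kato \cite{Ka}, and for odd two-dimensional representations by Bertolini--Darmon--Rotger \cite{BDR}. Darmon--Rotger \cite{DR} treated self-dual tensor products of two such representations by means of diagonal cycles. See also \cite{KLZ} for bounds on Selmer groups.

Over a totally real field $F\neq\Q$, the results known to us on such tensor products come from CM points, as in Longo \cite{Lo} and Nekov\'a\v r \cite{Ne}, and concern dihedral representations. Barrera--Molina \cite{BM} and Molina \cite{Mo} constructed triple product $p$-adic $L$-functions on Shimura curves over $F$, in the ordinary and finite slope cases. These interpolate central values at weights which are unbalanced at \emph{one} real place $\tau_0$, and those are the values that one expects to reach with diagonal cycles on a curve. The value $L(E,\rho_1\otimes\rho_2,1)$ belongs to the parallel weights $(2,1,1)$, which are unbalanced at \emph{every} real place. It is a period on a variety of dimension $[F:\Q]$, and it lies outside the range of interpolation.

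In this paper we overcome this obstacle and prove the rank $0$ conjecture for $\rho_1\otimes\rho_2$. The main new observation is that, modulo a prime $p$ which splits in $F$, the totally unbalanced period is already visible on a Shimura curve. Its quaternion algebra is ramified at all but one of the primes above $p$, whereas the algebra of \cite{BM,Mo} is split at $p$.

The proof has four steps. First, we restrict the weight one forms attached to $\rho_1$ and $\rho_2$ to a one-dimensional Goren--Oort stratum. By Tian--Xiao \cite{TX} this is the reduction of a Shimura curve at a prime $\dP_0\mid p$, and we lift the restricted forms to its mod $p$ \'etale cohomology (\S\ref{s:curves}). This step owes its ideas to Serre \cite{Se} and to the work of Gross, Coleman--Voloch and Gee on companion forms \cite{Gr,CV,Ge}. Second, we form a twisted cup product, modelled on the twisted diagonal cycles of \cite{DR}. Its singular part at $\dP_0$ is the product of the two forms, and it has no singular part at the other primes above $p$ (\S\ref{s:triple}). Third, we let the construction vary in Taylor--Wiles families (\S\ref{s:families}). Finally, in place of an Euler system argument, we show that a non-zero Selmer class would deform in these families with arbitrary behaviour at $p$, contradicting global reciprocity (\S\ref{s:selmer}). This last step adapts Ramakrishna's lifting method \cite{Ra} to a non-reductive group.

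\subsection{Main result}
Let $F\neq\Q$ be a totally real field, and let $E/F$ be a modular elliptic curve without complex multiplication over $\overline F$. Let $\rho_1,\rho_2:G_F\to\GL_2(\C)$ be irreducible, totally odd Artin representations with $\det\rho_1\cdot\det\rho_2=1$, and put $\rho=\rho_1\otimes\rho_2$. Let $H/F$ be a finite Galois extension through which $\rho$ factors.

\begin{thm}\label{t:main}
If $L(E,\rho,1)\neq0$, then
\[
\Hom_{\Gal(H/F)}(\rho,E(H)\otimes\C)=0 .
\]
Moreover, for a set of primes $p$ of positive density, no constituent of $\rho$ modulo $p$ occurs in the Selmer group $\Sel_p(E/H)\otimes\overline\F_p$. For these $p$, the $\rho$-part of the $p$-primary Tate--Shafarevich group of $E/H$ is trivial.
\end{thm}

There is no condition on the degree of $F$, on the conductors, on the local root numbers or on the projective images of the $\rho_i$. We record two consequences, for the same $E$.

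\begin{cor}\label{c:quintic}
Let $L/F$ be a quintic extension whose Galois closure has group $A_5$, and in which no real place of $F$ splits completely. If $L(E/L,1)\neq0$, then $E(L)$ is finite.
\end{cor}

\begin{cor}\label{c:ring}
Let $L/F$ be a quadratic extension of any signature. Let $\eta,\eta'$ be ring class characters of $L$ with $\eta'\neq\eta^{\pm1}$, and with opposite signs at every real place of $L$. If $L(E/L,\eta,1)L(E/L,\eta',1)\neq0$, then neither character occurs in $E(L^{\rm ab})\otimes\C$.
\end{cor}

When $\rho$ is reducible, our method needs the whole value $L(E,\rho,1)$ to be non-zero. It says nothing about one constituent if the $L$-value of another vanishes.

\section{Notations}\label{s:notations}

We assume throughout that $L(E,\rho,1)\neq0$. We enlarge $H$ so that it is Galois over $\Q$, splits $\rho_1$ and $\rho_2$, and contains the traces of the constituents of $\rho$. Since $\bigwedge^2\rho=\ad^0\rho_1\oplus\ad^0\rho_2$ has no invariants, every irreducible constituent of $\rho$ is orthogonal. Frobenius elements are arithmetic.

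By \cite{PS}, the $\rho_i$ come from cuspidal representations of parallel weight one. By the theorem of Harris--Kudla \cite{HK}, the non-vanishing of the central value implies that the trilinear period is non-zero on the transfers of these two representations and of $\pi_E$ to some quaternion algebra $D/F$. Weight one representations do not transfer to Hamilton's quaternions, so $D$ is totally indefinite. At a real place the invariant trilinear form is unique \cite{Pr}, and it is given by multiplication of lowest weight vectors. Hence there are holomorphic weight one forms $g,h$ on $D^\times$, attached to $\rho_1,\rho_2$ and defined over a number field, such that
\[
f:=\text{the $\pi_E$-component of }gh\quad\text{is non-zero.}
\]
Fix a neat open compact subgroup $U=\prod U_u\subset D^\times(\A_{F,f})$ fixing $g$ and $h$. Fix a finite set $S$ of finite places outside which $U$ is hyperspecial, $E$ has good reduction and $H/\Q$ is unramified.

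For a prime $p$ we put $k=\overline\F_p$ and $V=E[p]$, and we write $\epsilon$ for the mod $p$ cyclotomic character. We fix $\C\simeq\overline\Q_p$ and keep the same names for reductions modulo $p$. Scalars are extended to $k$ when needed. We suppose the following.

\begin{hyp}\label{hyp}\
\begin{itemize}
\item[(i)] The Frobenius class of $p$ in $\Gal(H/\Q)$ is that of complex conjugation.
\item[(ii)] $a_\dP(E)\notin\{0,1,-1\}$ for every $\dP\mid p$.
\item[(iii)] $p\geq7$ is prime to $S$, to $[H:\Q]$ and to the order of $F^\times\backslash\A_{F,f}^\times/(U\cap\A_{F,f}^\times)$, and $G_H\to{\rm Aut}(T_pE)$ is surjective.
\item[(iv)] $H^*(F_u,V\otimes\rho)=0$ and $H^2(F_u,\ad^0V)=0$ for $u\in S$.
\item[(v)] $g,h,f$ are $p$-integral, $f\not\equiv0$, and $\pi_E$ is not congruent to another weight two representation of $D^\times$ of level $U$.
\end{itemize}
\end{hyp}

These primes have positive density. Indeed, by Serre's open image theorem (ii) fails only on a set of density zero, and (iii) holds for large $p$. So does (v). For (iv), the torsion of $E$ over a local field is finite, which gives the first assertion by duality and the Euler characteristic formula. The second is dual to $H^0(F_u,\ad^0V(1))=0$. For large $p$ this follows from the Weil bounds if the reduction is potentially good, and from Tate's uniformization otherwise.

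By (i), $p$ splits completely in $F$, each ${\rm Frob}_\dP$ has eigenvalues $1,-1$ on $\rho_1$ and $\rho_2$, and the constituents of $\rho$ are defined over $\F_p$. By (ii) and the Hasse bound, at each $\dP\mid p$ there is an exact sequence
\[
0\longrightarrow V^+\longrightarrow V\longrightarrow V^-\longrightarrow0,
\]
where $V^-$ is unramified with Frobenius eigenvalue $\alpha_\dP\neq\pm1$. In particular
\begin{equation}\label{e:nonanom}
H^0(F_\dP,V^\pm\otimes\rho)=H^2(F_\dP,V^\pm\otimes\rho)=0 .
\end{equation}

We fix a real place $\tau_0$, and let $\dP_0\mid p$ be the corresponding prime. When we work at a prime $\dP\mid p$, we regard $K=W(k)[1/p]$ as the completed maximal unramified extension of $F_\dP$. We fix a primitive $p$-th root of unity $\zeta$.

\section{Shimura curves and modular forms modulo $p$}\label{s:curves}

In this section we move $g$ and $h$ to a Shimura curve and realize them in its \'etale cohomology.

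\subsection{Shimura curves and Igusa curves}\label{ss:igusa}
Let $B/F$ be the quaternion algebra ramified at the places where $D$ is ramified, at the real places $\tau\neq\tau_0$, and at the primes $\dP\neq\dP_0$ above $p$. Put
\[
G=B^\times(\A^p_{F,f})=D^\times(\A^p_{F,f}).
\]
We consider three towers $X_2\to X_1\to X$ of Shimura curves for $B$ over $F$, indexed by the level in $G$. The curve $X$ has maximal level at $p$. At $\dP\neq\dP_0$, both $X_1$ and $X_2$ have as level the pro-$p$ radical of $\cO_{B_\dP}^\times$. At $\dP_0$, the level of $X_1$ is the pro-$p$ Iwahori subgroup and that of $X_2$ is $1+p{\rm M}_2(\Z_p)$. Cohomology is taken at a finite level contained in $U$, and universal objects at infinite level. The group
\[
\T=\prod_{\dP\mid p}\T_\dP,\qquad \T_{\dP_0}=(\F_p^\times)^2,\qquad \T_\dP=\F_{p^2}^\times\quad(\dP\neq\dP_0),
\]
acts on $X_1$. We write $\T_\dP^1$ for the elements of reduced norm one. They act trivially on the set of geometric components.

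We recall the following facts from \cite{Ca} and \cite{Ja}; see also \cite{Ge}. The curve $X$ has a smooth model at $\dP_0$, carrying a $G$-equivariant $p$-divisible group $\cE$ of dimension $1$ and height $2$. Let $Y$ be its geometric special fibre. The curve $X_1$ has a semistable model over $\Q_p(\zeta)$, with geometric special fibre $\cY=I\cup I'$. Here $I$ and $I'$ are smooth Igusa curves defined over $\F_p$, crossing at the supersingular points, which are fixed by $\T^1_{\dP_0}$. We take $I$ to be the one on which the marked subgroup of $\cE[p]$ is generically multiplicative. The inertia group acts on $I$ and on $I'$ by $\epsilon$ composed with the two coordinate cocharacters of $\T_{\dP_0}$, up to a common inversion.

On the ordinary locus of $I$, the level structure exhibits $\cE[p]$ as an extension of $\Z/p$ by $\mu_p$. Its class is the Serre--Tate parameter $q$ modulo $p$-th powers, and $\vartheta=\dlog q$ is a $G$-invariant differential on $I$, defined over $\F_p$. The level structure also gives a section of $\omega_\cE$ with simple zeros exactly at the supersingular points. Its square corresponds to $\vartheta$ under the Kodaira--Spencer map \cite{Kz}. Thus $\vartheta$ vanishes to order $p$ at these points.

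Let $\bU$ be the $k$-linear Cartier operator of $I$, and let $\bV$ be the $k$-linear pullback of functions by Frobenius. We let $\bU$ act on functions by $\bU(\phi)\vartheta=\bU(\phi\vartheta)$. Then
\begin{equation}\label{e:UV}
\bU(1)=1,\qquad \bU(\bV\phi\cdot\phi')=\phi\cdot\bU\phi' .
\end{equation}
Let $(P_1,P_2)$ be the basis of $\cE[p]$ on $X_2$. Let $\pi_0:X_2\to X_1$ be the map which marks $\langle P_1\rangle$, and let $\pi_1:X_2\to X_1$ be the map which divides by $\langle P_2\rangle$ and marks the image of $\langle P_1\rangle$. By the congruence relation \cite[\S10]{Ca}, the Hecke operator $\pi_{0*}\pi_1^*$ acts on differentials on $I$ as $z\bU$. Here $z$ is an automorphism of $X_1$ coming from $\T$ and the centre of $B^\times(\A_{F,f})$.

We normalize the spherical Hecke operators so that the Eichler--Shimura relation on $H^1(\overline X_1,k(1))$ reads
\[
{\rm Frob}_\ell^2-T_\ell\,{\rm Frob}_\ell+N\ell\,S_\ell=0 .
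\]
A maximal ideal of the Hecke algebra is \emph{attached to} a representation $r$ if it turns these polynomials into the characteristic polynomials of $r$. If $r$ is absolutely irreducible, the subspace of $H^1(\overline X_1,k(1))$ killed by this ideal is a sum of copies of $r$ \cite{BLR}. All Jordan--H\"older factors of the localization are then isomorphic to $r$, and the localizations of $H^0$ and $H^2$ vanish.

\subsection{Restriction to a Goren--Oort stratum}
Let $\cH$ be the geometric special fibre of the Shimura variety of $D^\times$ with maximal level at $p$. It carries Hodge bundles $\omega_\dP$, partial Hasse invariants ${\rm Ha}_\dP\in H^0(\cH,\omega_\dP^{p-1})$, and the $G$-equivariant bundle $\omega=\bigotimes\omega_\dP$. We twist the action on $\omega$ by an integral power of $|\Nrd|$, and if necessary replace both $\rho_i$ by their duals, so that $g,h\in H^0(\cH,\omega)$ are killed by the ideals $\dn_1,\dn_2$ attached to $\rho_1,\rho_2$. Then $f\in H^0(\cH,\omega^2)$ is killed by the ideal $\dm$ attached to $V(-1)$.

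For a set $J$ of primes above $p$, let $Z_J\subset\cH$ be the smooth subvariety where ${\rm Ha}_\dP=0$ for all $\dP\notin J$. Since $p$ splits completely, \cite[Theorem 5.2]{TX} identifies $Z_J$, equivariantly for $G$, with the special fibre of a quaternionic Shimura variety. Its algebra is obtained from $D$ by ramifying at the primes $\dP\notin J$ and at the corresponding real places. In particular $Z_{\{\dP_0\}}\simeq Y$.

\begin{lemma}\label{l:inj}
The restriction map $H^0(\cH,\omega^2)\to H^0(Y,\omega^2)$ is injective.
\end{lemma}
\begin{proof}
The kernel of restriction from $Z_J$ to $Z_{J-\{\dP\}}$ is $H^0(Z_J,\omega^2\otimes\omega_\dP^{1-p})$. So it suffices to show that $\bigotimes\omega_{\dP'}^{n_{\dP'}}$ has no sections on $Z_J$ if $n_\dP<0$ for some $\dP\in J$ (compare \cite{DK}).

If $J=\{\dP\}$, then $Z_J$ is a proper curve on which $\omega$ is ample and the other $\omega_{\dP'}$ are torsion, so the degree is negative. Otherwise choose $\dP'\in J-\{\dP\}$. The divisor $Z_{J-\{\dP'\}}$ is non-empty, and it meets every component of $Z_J$ because $G$ permutes them transitively. Divide a non-zero section by the largest possible power of ${\rm Ha}_{\dP'}$ and restrict it to this divisor. The result is non-zero and $n_\dP$ is unchanged, so we conclude by induction.
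\end{proof}

We also need to identify the bundle $\omega$ on $Y$. Similar comparisons are made in \cite{DKS} and \cite{Ya}.

\begin{prop}\label{p:a}
The pullback of $\omega$ to $I$ has a $G$-invariant section $\ba$, which is an eigenvector for $\T$ and has simple zeros exactly at the supersingular points. Let $\chi$ and $\psi$ be the characters of $\T$ on $\vartheta/\ba$ and $\vartheta/\ba^2$. On every $\T^1_\dP$, the character $\chi$ is $x\mapsto x^{\pm1}$. The character $\psi$ is trivial on $\T^1_{\dP_0}$ and equals $\chi^2$ on $\T_\dP$ for $\dP\neq\dP_0$.
\end{prop}
\begin{proof}
We first work on the neutral component $Y^0$, equivariantly for the norm one subgroup $G^1\subset G$. There the isomorphism of \cite{TX} is its unitary version \cite[Theorem 5.8]{TX}. It is given by a $p$-quasi-isogeny between the universal abelian schemes $A$ on the stratum and $A'$ on the curve.

This quasi-isogeny is an isomorphism at $\dP_0$. Therefore $\omega_{\dP_0}\simeq\omega_\cE$: both are reductions of the equivariant extension, unique up to scalars, of the weight one automorphic bundle to the smooth model.

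At $\dP\neq\dP_0$ the signature of $A'$ is $(2,0)$. Thus $A'[\dP^\infty]$ is the tensor product of a constant formal group with the tautological \'etale $\cO_{B_\dP}$-module. By the construction of the quasi-isogeny, the Hodge line of $A$ is a quotient of two consecutive lattices in the Dieudonn\'e module of $A'[\dP^\infty]$, in the chain defined by the polarization. Hence $\omega_\dP$ is the line bundle associated with a graded piece of $\cO_{B_\dP}$, on which $\T^1_\dP$ acts by $x^{\pm1}$.

We obtain a line bundle $\mathcal L$, associated with a character of $\prod_{\dP\ne\dP_0}\T_\dP$ of this form, such that $\mathcal N=\omega\otimes\omega_\cE^{-1}\otimes\mathcal L^{-1}$ has a $G^1$-invariant trivialization on $Y^0$. The stabilizer of $Y^0$ in $G$ acts on it by $\nu\circ\Nrd$, where $\nu$ is a smooth character of the closure of $\cO^\times_{F,(p),+}$.

To determine $\nu$, take a supersingular point of $Y^0$. It is fixed by the $p$-units of the totally definite algebra $B'$ obtained from $B$ by ramifying at $\tau_0$ and $\dP_0$. On $\cH$ by the moduli interpretation, and on $Y$ by \cite[\S11]{Ca}, this group acts on the fibres of the three bundles through its reduction modulo $p$. Every totally positive element congruent to $1$ modulo $p$ is the reduced norm of an element of $B'$ congruent to $1$ modulo $p$. So on $\cO^\times_{F,(p),+}$ the character $\nu$ factors through $(\cO_F/p)^\times$.

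After twisting $\mathcal L$ by a character of $\T$ which factors through $\Nrd$, the bundle $\mathcal N$ is therefore $G$-equivariantly trivial. We take for $\ba$ the product of the tautological sections of $\omega_\cE$ and $\mathcal L$ on $I$.
\end{proof}

From now on we identify a weight one form $g$ with the function $g/\ba$ on $I$, and similarly in weight two.

\subsection{Weight one forms in \'etale cohomology}
A class in $H^1(\overline X_1,\mu_p)$ is represented by a function $u$ whose divisor is divisible by $p$. The reduction of $du/u$ is a section of the dualizing sheaf $\omega_\cY$. We denote by $\dlog$ the $k$-linear extension of this map.

\begin{lemma}\label{l:ord}
Let $\dn$ be attached to an absolutely irreducible representation whose restriction to the inertia group at $\dP_0$ has only powers of $\epsilon$ as Jordan--H\"older factors. For every character $\xi$ of $\T$ there is an exact sequence
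\[
0\to H^1(\cY,k)(1)[\xi]_\dn\to H^1(\overline X_1,k(1))[\xi]_\dn\xrightarrow{\dlog}H^0(\cY,\omega_\cY)[\xi]_\dn\to0
\]
whose outer terms have the same dimension. A Frobenius element $\varphi\in G_{\Q_p(\zeta)}$ acts on the last term as the $k$-linear Cartier operator.
\end{lemma}
\begin{proof}
The Jacobian is semistable over $K(\zeta)$. Consider the factor of the $p$-divisible group of its Raynaud extension cut out by $\dn$ and its conjugates. Its $p$-torsion is an iterated extension of group schemes of order $p$ with constant generic fibre. The ramification index is $p-1$, so by the Oort--Tate classification these are $\mu_p$ or $\Z/p$. Thus the factor is ordinary, and the sequence is the usual one separating the multiplicative part from the \'etale quotient. The last assertion holds because logarithmic differentials are fixed by the absolute Cartier operator.
\end{proof}

Let $e_1,e_{-1}$ be a basis of $\rho_1$ with $\varphi e_s=se_s$, and let $e'_1,e'_{-1}$ be such a basis of $\rho_2$.

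\begin{prop}\label{p:ab}
We have $\bU g=\bV g$. For $s=\pm1$ put $g_s=\frac12(g+s\bV g)$. There is a $G_F$-equivariant map $a_s:\rho_1\to H^1(\overline X_1,k(1))[\chi]$, of level $U$, such that
\[
\dlog a_s(e_s)|_I=g_s\vartheta,\qquad a_s(e_{-s})\in H^1(\cY,k)(1).
\]
The same holds for $h$, with maps $b_s:\rho_2\to H^1(\overline X_1,k(1))[\chi]$.
\end{prop}
\begin{proof}
Put $P=H^1(\overline X_1,k(1))[\chi]_{\dn_1}$ and $\Omega=H^0(I,\Omega^1)[\chi]_{\dn_1}$. The function $g$ has at most simple poles, at the supersingular points, where $\vartheta$ vanishes to order $p$. Hence $g\vartheta$ and $\bV g\cdot\vartheta$ belong to $\Omega[\dn_1]$. They are non-zero by Lemma \ref{l:inj} applied to $gh$.

Since $\chi$ is non-trivial on $\T^1_{\dP_0}$, differentials in the $\chi$-eigenspace have no residues. So the last term of Lemma \ref{l:ord} is the sum of $\Omega$ and of its analogue for $I'$. Inertia acts on the two summands by different characters, while $\rho_1$ is unramified. Hence the second summand vanishes, and $\dim P=2\dim\Omega$.

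The operator $z^{-1}\pi_{0*}\pi_1^*$ commutes with $G_F$ and induces $\bU$ on $\Omega$. Let $P_s\to\Omega_s$ be the induced surjection on generalized eigenspaces for $s\in k$. On $P_s$ the element $\varphi$ has the eigenvalues $1$ and $-1$ with equal multiplicities, and on $\Omega_s$ it has only the eigenvalue $s$. By counting dimensions, only $s=\pm1$ occur, and the generalized $s$-eigenspace of $\varphi$ in $P_s$ maps isomorphically onto $\Omega_s$. This isomorphism is Hecke equivariant.

Write $P_s[\dn_1]=\rho_1\otimes M_s$. Then $\dlog$ identifies $e_s\otimes M_s$ with $\Omega_s[\dn_1]$ and kills $e_{-s}\otimes M_s$. In particular $\bU^2=1$ on $\Omega[\dn_1]$. As $\bU\bV g=g$, this gives $\bU g=\bV g$ and $\bU g_s=sg_s$. Let $m\in M_s$ correspond to $g_s\vartheta$, and put $a_s(x)=x\otimes m$.
\end{proof}

\begin{rmk}\label{r:descent}
The $\chi$-eigenspace of $H^0(\overline X_1,k)$ is zero. Hence the values of $a_s$ and $b_s$ come from unique classes in $H^1(X_{1,H},k(1))[\chi]$.
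\end{rmk}

\section{Triple products in \'etale cohomology}\label{s:triple}

Let $n$ be the automorphism $P_2\mapsto P_1+P_2$ of $X_2$. For $a,b\in H^1(X_{1,H},k(1))$ we define
\[
a\star b=\pi_{0*}\left(\pi_1^*a\cup n^*\pi_1^*b\right)\in H^2(X_{1,H},k(2)).
\]
This product commutes with $G$ and with $\Gal(H/F)$. We study it at each prime above $p$.

\subsection{Computations in Serre--Tate coordinates}\label{ss:ST}
We work at $\dP_0$. Fix a generic point of $I$. Let $\cK$ be the fraction field of the strict henselization of the smooth model of $X$ at its image. The corresponding fields for $X_1$ and $X_2$ are $\cK(\zeta)$ and $\cK(\zeta,t)$, where $t^p=q$. The fields $\cK$ and $\cK(t)$ are absolutely unramified.

Put $\lambda=\zeta-1$. For $\cK(\zeta)$ and $\cK(\zeta,t)$, let $\Fil^m\subset H^2(\,\cdot\,,\mu_p^{\otimes2})=K_2/p$ be generated by the symbols $\{1+\lambda^mx,y\}$ with $x$ integral. Then $\Fil^p=0$. By Bloch--Kato \cite{BK}, for $0<m<p$ the rule
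\[
\{1+\lambda^mx,y\}\longmapsto x\dlog y\qquad(y\text{ a unit})
\]
identifies $\Fil^m/\Fil^{m+1}$ with the differentials of the residue field.

\begin{defi}
A class in $H^2(X_{1,K(\zeta)},k(2))$ \emph{has residue} $\beta$, a rational differential on $I$, if at every generic point of $I$ it lies in $\Fil^1\otimes k$ and maps to $\beta$ under the $k$-linear extension of the above rule.
\end{defi}

Residues are compatible with $G$ and $\T$, hence with the Hecke operators. A class $u\cup c$ with $u\in W(k)^\times$ has residue zero, since it lies in $\Fil^{p-1}$.

\begin{prop}\label{p:rec}
Let $a$ and $b$ be $G$-translates of $a_s(e_s)$ and $b_{s'}(e'_{s'})$, and write $\dlog a|_I=\phi\vartheta$ and $\dlog b|_I=\phi'\vartheta$. Then $a\star b$ has residue $\pm z\bU(\phi\phi'\vartheta)$, with a universal sign.
\end{prop}
\begin{proof}
The class $a$ is defined over $K$ and is an eigenvector for $\T$. So its restriction to $\cK(\zeta)$ is an eigenvector for $\Gal(\cK(\zeta)/\cK)$. Unless $a=0$, its logarithmic derivative is non-zero, and this forces the restriction to lie in $\cK^\times\otimes k$. Its valuation is a locally constant function on $I$ in the $\chi$-eigenspace, hence zero. The same applies to $b$.

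By bilinearity we may thus assume that $\pi_1^*a$ and $\pi_1^*b$ are the Kummer classes of units $u,u'$ of $\cK(t)$. Dividing by $\langle P_2\rangle$ replaces the Serre--Tate parameter $q$ by $t$. So $\pi_1^*\vartheta=\dlog t$, and
\[
\dlog u=\pi_1^*\phi\cdot\dlog t,\qquad\dlog u'=\pi_1^*\phi'\cdot\dlog t.
\]
The automorphism $n$ fixes $\cK(\zeta)$ and multiplies $t$ by $\zeta^{\pm1}$. Expanding $u'$ in powers of $t$, we find
\[
n^*u'/u'\equiv1\pm\lambda\,\pi_1^*\phi'\pmod{\lambda^2}.
\]
The group $K_2/p$ of the residue field embeds in $\Omega^2=0$, and $\cK(t)$ is absolutely unramified. Therefore $\{u,u'\}\in\Fil^{p-1}$. It follows that $\{u,n^*u'\}$ lies in $\Fil^1$ and maps to $\pm\pi_1^*(\phi\phi'\vartheta)$.

It remains to compute the norm to $\cK(\zeta)$. Each graded piece is generated by the symbols $\{1+\lambda^myt^i,t\}$, with $y$ a unit of $\cK$ and $0\leq i<p$. For $i=0$ the norm is $\{1+\lambda^my,q\}$. For $i\neq0$ the Steinberg relation gives
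\[
i\{1+\lambda^myt^i,t\}=-\{1+\lambda^myt^i,-\lambda^my\}.
\]
The norm of this symbol vanishes, because the norm $1+\lambda^{mp}y^pq^i$ of its first entry is a $p$-th power. Thus the norm preserves the filtration and induces the trace $\pi_{0*}$ on differentials. We conclude since $\pi_{0*}\pi_1^*=z\bU$.
\end{proof}

\begin{lemma}\label{l:mult}
Let $a,b,c\in H^1(X_{1,K(\zeta)},k)$. If $c$ and one of $a,b$ come from $H^1(\cY,k)$, then $(a\star b)\cup c=0$.
\end{lemma}
\begin{proof}
The pullbacks of these two classes extend to some proper model of $X_2$. On that model $H^2(\,\cdot\,,\Z/p)=0$, by proper base change and Artin--Schreier theory. Now use the projection formula.
\end{proof}

\subsection{Triple products at $\dP\neq\dP_0$}
We now work at a prime $\dP\mid p$ where $B$ ramifies. Let $\chi'$ be the restriction of $\chi$ to $\T'=\prod_{\dP'\neq\dP_0}\T_{\dP'}$.

\begin{thm}\label{t:CD}
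Let $a,b\in H^1(X_{2,K},k(1))[\chi']$ and $c\in H^1(X_{2,K},k(-1))[\chi'^{-2}]$. Then $a\cup b\cup c=0$ in $H^3(X_{2,K},k(1))$.
\end{thm}

The idea is that all three classes extend to flat cohomology. By linearity we may take coefficients in $\F_{p^2}$. On $C=X_{2,K}/\T'$ there is then a local system $\cG$ of rank one over $\F_{p^2}$, with Cartier dual $\cG^D$, such that
\[
a,b\in H^1(C,\cG),\qquad c\in H^1(C,\Hom_{\F_{p^2}}(\cG,\cG^D)).
\]
We treat each connected component of $C$ separately, and we may assume $a\neq0$ on it.

Let $\pi^{p^2-1}=-p$, and let $\theta$ be the fundamental character of $\Gal(K(\pi)/K)$, so that $\epsilon=\theta^{p+1}$. Valuations are normalized by $v(\pi)=1$.

By the \v Cerednik--Drinfeld theorem \cite{BZ}, $C$ has a regular semistable model $\cX$ over $W(k)$, and the $\T'$-covering is Drinfeld's first covering times an unramified one. Drinfeld's covering is the torsor of generators of a Raynaud group scheme. Along each component of $\cX_k$, inertia acts on this scheme by $\theta$ or $\theta^p$ \cite{Te}. By Proposition \ref{p:a}, there is therefore an integer $r\equiv\pm1\pmod{p+1}$ such that along each component inertia acts on $\cG$ by $\theta^r$ or $\theta^{pr}$.

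In this subsection, $\cO$ denotes the completed strict henselization of $\cX$ at a generic point of $\cX_k$. Let $\cK$ be its fraction field and $\mathfrak k$ its residue field. Filter $\cK(\pi)^\times/p$ by the images of $1+\pi^m\cO[\pi]$. For $0<m<p(p+1)$, the graded piece of \emph{level} $m$ is $\mathfrak k$ if $p\nmid m$, and $\mathfrak k/\mathfrak k^p$ if $p\mid m$. The higher levels vanish. We call $p(p+1)-m$ the \emph{conductor}. The group $\Gal(\cK(\pi)/\cK)$ acts on level $m$ by $\theta^m$. Hence
\begin{equation}\label{e:cond}
\text{conductors in }H^1(\cK,\F_{p^2}(\theta^j))\text{ are congruent to $j$ or $pj$ modulo }p^2-1 .
\end{equation}
This includes level $0$ and the valuation, which both count as conductor $p(p+1)$.

\begin{lemma}\label{l:cond}
We have $\theta^r\in\{\theta,\theta^p\}$. At every generic point of $\cX_k$, the conductors of $a$ and $b$ are at most $p^2$, and that of $c$ is at most $p^2-p$.
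\end{lemma}
\begin{proof}
Let $\cS$ be the normalization of $\cX$ in $X_{2,K(\pi)}$. By Abhyankar's lemma, $\cS_k$ is a reduced nodal curve, and the strict local rings of $\cS$ have class groups of order prime to $p$. Let $x$ be one of the three classes, and suppose $x\neq0$.

By \eqref{e:cond}, the valuations of $x$ along the components vanish. So $x$ defines a section of the \'etale sheaf $\cO_\cS^\times/p\otimes\F_{p^2}$ along $\cS_k$. This section is non-zero. Indeed, the direct image to $\cX$ of the coefficient sheaf vanishes on $\cX_k$, so a locally trivial class is trivial.

Filter $\cO_\cS^\times/p$ by levels as above. The graded pieces are $\cO_{\cS_k}^\times/p$ for $m=0$, then $\cO_{\cS_k}$ for $p\nmid m$, and $\cO_{\cS_k}/\cO_{\cS_k}^p$ for the other $m<p(p+1)$. They inject into their generic stalks, because a function on a nodal curve which is a $p$-th power on each branch is a $p$-th power.

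Let $m$ be the level of the leading term of $x$. If $p\nmid m$, this term is a regular function on the proper curve $\cS_k$, so it is locally constant. This is impossible, since $\chi'$ and $\chi'^{-2}$ are non-trivial on $\T_\dP^1$. Thus the largest conductor of $x$ is $pi$ for some $0<i\leq p+1$.

For $x=a$ or $b$, \eqref{e:cond} gives $i\equiv r$ or $pr$ modulo $p^2-1$. So $i\equiv\pm1\pmod{p+1}$, and $i\in\{1,p\}$. This proves the assertions on $r$, $a$ and $b$. The coefficients of $c$ then have inertial character $\theta^{\pm(p-1)}$, so for $x=c$ we get $i=p-1$.
\end{proof}

\begin{lemma}\label{l:flat}
The classes $a$ and $b$, viewed as extensions of $\cG^D$ by $\mu_p$, and $c$, viewed as an extension of $\cG$ by $\cG^D$, come from exact sequences of finite flat group schemes over $\cO$.
\end{lemma}
\begin{proof}
For $j=1,2$, let $\Phi_j$ be the formal group with logarithm $l_j(x)=\sum_ix^{p^{ji}}/p^i$. The Artin--Hasse exponential $E_p$ identifies $\Phi_1$ with $\widehat{\mathbb G}_m$. By Lemma \ref{l:cond}, both $\cG$ and $\cG^D$ are isomorphic over $\cK$ to $\Phi_2[p]$, with conjugate $\F_{p^2}$-structures.

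For $t\in\cO$ define a series $\mu$ without constant term by
\[
p\mu(x)=l_j(tx^p)+\mu(x^{p^2}).
\]
By Hazewinkel's functional equation lemma \cite[\S10]{Ha}, $(l_2(x),\,l_j(y)+\mu(x))$ is the logarithm of a formal group over $\cO$. It is an extension of $\Phi_2$ by $\Phi_j$, so its $p$-torsion is a flat extension of $\Phi_2[p]$ by $\Phi_j[p]$. Comparing logarithms gives, in this group,
\[
[p](x,0)=\exp(px,0)+(x^{p^2},0)+(0,tx^p).
\]
Let $0\neq x\in\Phi_2[p]$, so that $v(x)=1$. The first two terms add up to a point of $\Phi_j$ with logarithm $\mu(x^{p^2})$. Its valuation exceeds $p(p+1)$, so it is divisible by $p$. Thus, over $\cK(\pi)$ and up to sign, the extension class sends $x$ to the Kummer class of $tx^p$ in $\Phi_j$.

Flat extensions form a subgroup. So it is enough to show that these classes give all leading terms allowed by \eqref{e:cond} and Lemma \ref{l:cond}.

For $a$ and $b$ take $j=1$. The allowed conductors are $p^2$, $p$ and $1$. The unit $E_p(tx^p)$ has leading term $t$ in conductor $p^2$, up to a constant in $k^\times$. We now use $E_p(y)^p=\exp(py)E_p(y^p)$. If $t=t_1^p$, the unit is equivalent to $\exp(-pt_1x)$, with leading term $t_1$ in conductor $p$. If moreover $t_1=t_2^p$, replace $-px$ by $x^{p^2}$, which changes the unit only beyond level $p(p+1)$. The same identity then gives $\exp(-pt_2x^p)$, with leading term $t_2$ in conductor $1$.

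For $c$ take $j=2$. The class is $\F_{p^2}$-semilinear in $x$, as required, and the allowed conductors are $p^2-p$ and $p-1$. Putting $y=\pi y_1$ in $[p](y)=tx^p$ gives
\[
y_1^{p^2}-y_1\equiv t\,(x/\pi^p)^p
\]
modulo the maximal ideal. Its $\Z/p$-quotients are Artin--Schreier equations with the same right hand side, up to Teichm\"uller factors. An Artin--Schreier equation with right hand side $w$ corresponds, to leading order, to the unit $1+\lambda^pw$. So we get the leading term $t$ in conductor $p^2-p$. If $t=t_1^p$, the right hand side may be replaced by $t_1x/\pi^p$, which gives $t_1$ in conductor $p-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:CD}]
Finite flat models over an absolutely unramified discrete valuation ring are unique \cite{Ray}. So the sequences of Lemma \ref{l:flat} descend, and they extend over the complement of finitely many closed points of $\cX$.

At each closed point, the local ring is regular of dimension two, and $p$ does not lie in the $p$-th power of its maximal ideal. For such a ring, Vasiu--Zink \cite[Theorem 3 and \S4]{VZ} prove that short exact sequences of finite flat commutative $p$-group schemes extend from the punctured spectrum.

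Hence $\cG$ extends to $\cX$, the classes $a$ and $b$ come from $H^1_{\rm fl}(\cX,\cG)$, and $c$ defines a connecting map
\[
\delta_c:H^1_{\rm fl}(\cX,\cG)\longrightarrow H^2_{\rm fl}(\cX,\cG^D).
\]
The trace from $\F_{p^2}$ to $\F_p$ of $a\cup b\cup c$ is the restriction of $\pm\delta_c(a)\cup b\in H^3_{\rm fl}(\cX,\mu_p)$.

This group is zero. Indeed, it is the \'etale hypercohomology of $\mathbb G_m\xrightarrow{p}\mathbb G_m$, whose cohomology sheaves are $p$-torsion and lie in degrees $0$ and $1$. By proper base change it may be computed on $\cX_k$, which has $p$-cohomological dimension at most $1$. Multiplying $a$ by elements of $\F_{p^2}$ finishes the proof.
\end{proof}

\section{Taylor--Wiles families}\label{s:families}

In this section we let the triple product vary with $V$, and we deduce a constraint on the Selmer groups of the deformations of $V$.

\subsection{Deformation rings}
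A \emph{Taylor--Wiles prime} is a prime $\ell\notin S$ of $F$, prime to $p$, which splits completely in $H(\zeta)$ and whose Frobenius has distinct eigenvalues $\alpha_\ell^{\pm1}$ on $V$. Then $H^*(F_\ell,V\otimes\rho)=0$. Let $\Delta_\ell$ be the maximal $p$-quotient of $(\cO_F/\ell)^\times$. For a finite set $Q$ of such primes put $\Delta_Q=\prod_{\ell\in Q}\Delta_\ell$.

All deformations of $V$ have characteristic $p$ and determinant $\epsilon$. A deformation $V_A$ is \emph{ordinary} at $\dP$ if it has an unramified free quotient $V_A^-$ of rank one; we write $V_A^+$ for the kernel. Let $R_Q$ be the universal ring for deformations unramified outside $S$, $Q$ and $p$. It is topologically generated by traces of Frobenius elements. Let $R_Q^\ord$ be its quotient where we impose ordinarity at all $\dP\mid p$.

Let $R_\dP$ be the universal lifting ring at $\dP$, and let $\mathfrak I_\dP\subset R_\dP$ be the ideal of the ordinary locus. Since $\alpha_\dP^2\neq1$, we have $H^2(F_\dP,\Hom(V^-,V^+))=0$, and $R_\dP/\mathfrak I_\dP$ is a power series ring in four variables.

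At $\ell\in Q$, every deformation is a sum of two characters. The one lifting $\alpha_\ell$ defines a map $\Delta_\ell\to R_Q^\times$. The following is a standard minimal $R=\mathbf T$ statement. We include a short proof in the spirit of \cite{Kh}.

\begin{lemma}\label{l:RT}
The map $k[\Delta_Q]\to R_Q^\ord$ is an isomorphism.
\end{lemma}
\begin{proof}
Apply the Taylor--Wiles construction \cite{DDT} to a Shimura set or curve with the same finite ramification as $D$. It gives a non-zero $R_Q^\ord$-module, free over $k[\Delta_Q]$. By Hypothesis \ref{hyp}(v), the ring acts on the coinvariants through $k$. In particular our map is injective.

For $Q=\{\ell\}$, reduce this module modulo the square of the augmentation ideal and take a diagonal matrix coefficient. We get an ordinary first order deformation ramified at $\ell$. By global reciprocity, every class in the dual Selmer group of $R^\ord_\emptyset$ is trivial at $\ell$. This holds for all Taylor--Wiles primes, so that group is zero (see the proof of Lemma \ref{l:cheb}).

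By the Greenberg--Wiles formula, the tangent space of $R_\emptyset^\ord$ has the same dimension. Thus $R^\ord_\emptyset=k$. Since this is the quotient of $R_Q^\ord$ by the augmentation ideal, our map is surjective.
\end{proof}

\subsection{The product of $g$ and $h$ in families}
Let $U_Q\subset U$ consist of the elements which, modulo each $\ell\in Q$, are upper triangular with ratio of diagonal entries trivial in $\Delta_\ell$. Let $U'_Q\subset U_Q$ consist of those which are scalar modulo each $\ell\in Q$, and write $\tr$ for the trace from $U'_Q$ to $U_Q$. Put
\[
\gamma_j=\prod_{\ell\in Q}\begin{pmatrix}\varpi_\ell&j\\0&1\end{pmatrix}\quad(j=0,1),\qquad \Theta_Q(g,h)=\tr(\gamma_0g\cdot\gamma_1h)_\dm ,
\]
where the subscript denotes the $\dm$-primary component.

The form $\Theta_Q(g,h)$ is the reduction of a cusp form of weight two and level prime to $p$. The Galois representations occurring in it are, after one Tate twist, Barsotti--Tate lifts of $V$, hence ordinary. Their determinant is cyclotomic by Hypothesis \ref{hyp}(iii). So the Hecke algebra acts on $\Theta_Q(g,h)$ through $R_Q^\ord$.

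\begin{lemma}\label{l:faithful}
The annihilator of $\Theta_Q(g,h)|_Y$ in $R_Q^\ord$ is zero.
\end{lemma}
\begin{proof}
By Lemma \ref{l:inj} we may work on $\cH$. Consider the summand where $U_\ell-\alpha_\ell$ is nilpotent for all $\ell\in Q$. By local-global compatibility, $\Delta_Q\subset R_Q^\ord$ acts on it by the diamond operators, up to inversion. The norm element generates the socle of $k[\Delta_Q]$. So it suffices to show that the trace of $\Theta_Q(g,h)$ to Iwahori level has non-zero component in this summand.

At Iwahori level the $\dm$-part is old at $Q$, since $\alpha_\ell^2\neq1$. The computation is therefore local at each $\ell$, and we may take $Q=\{\ell\}$. Put $w=\diag(1,\varpi_\ell)$ and $a=\alpha_\ell+\alpha_\ell^{-1}\neq\pm2$. Modulo $p$ we have $N\ell=1$, $T_\ell g=2g$ and $T_\ell h=2h$, and the centre of $\GL_2(F_\ell)$ acts trivially.

The Iwahori subgroup acts doubly transitively on the cosets defining $U_\ell=T_\ell-w$. Hence the trace is the $\dm$-part of
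\[
(2g-wg)(2h-wh)-(T_\ell-w)(gh)=(4-T_\ell+2w)(gh)-2A,
\]
where $A=g\cdot wh+wg\cdot h$. The form $A$ is fixed by the Atkin--Lehner involution, so $A_\dm=f'+wf'$ with $f'$ of level $U$. Taking the trace to level $U$ gives $4f=(2+a)f'$. We obtain
\[
\frac{2-a}{2+a}\,(af-2wf)=\frac{2-a}{2+a}\left(\alpha_\ell(f-\alpha_\ell^{-1}wf)+\alpha_\ell^{-1}(f-\alpha_\ell wf)\right).
\]
The component with $U_\ell=\alpha_\ell$ is a unit times $f-\alpha_\ell^{-1}wf$. It is non-zero, since its trace to level $U$ is $(1-\alpha_\ell^{-2})f$.
\end{proof}

\subsection{Galois cohomology classes}
Put
\[
\cM=H^1(\overline X_1,k(2))[\psi]_\dm\qquad\text{at level }U_Q .
\]
By the Eichler--Shimura relation and \cite{Ca2}, the Hecke algebra acts on $\cM$ through $R_Q$, and $\cM$ is the tensor product of the universal deformation with an $R_Q$-module.

At $\dP_0$, Lemma \ref{l:ord} gives a submodule $\cM^+$ of half the dimension. As $\psi$ is trivial on $\T^1_{\dP_0}$, the module $\cM$ comes, up to a twist, from a curve of Iwahori level at $\dP_0$, which is semistable over $K$. So inertia acts on $\cM^+$ and on $\cM/\cM^+$ by $\epsilon^j$ and $\epsilon^{j-1}$, for some $j$. Comparison with $V$ gives $j=1$. Hence $\mathfrak I_{\dP_0}$ kills $\cM$, and $\cM/\cM^+$ is the module of coinvariants $\cM_{I_{\dP_0}}$ of inertia.

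Fix signs $s,s'$. For $x\otimes y\in\rho$, project
\[
\tr\left(\gamma_0a_s(x)\star\gamma_1b_{s'}(y)\right)
\]
to $H^2(X_{1,H},k(2))[\psi]_\dm=H^1(H,\cM)$, using Remark \ref{r:descent}. This is equivariant for $\Gal(H/F)$, whose order is prime to $p$. We obtain a class
\[
\kappa\in H^1(F,\cM\otimes\rho^\vee).
\]
It is unramified outside $S$, $Q$ and $p$, where the curves have good reduction. At $\dP_0$ it has four components, one for each basis vector of $\rho$. Let $\kappa_0\in H^1(F_{\dP_0},\cM\otimes\delta)$ be the component at $e_s\otimes e'_{s'}$, where $\delta$ is the unramified character with Frobenius value $ss'$.

\begin{prop}\label{p:kappa}\
\begin{itemize}
\item[(i)] For $\dP\neq\dP_0$, the image of $\kappa$ in $H^1(F_\dP,\cM_{I_\dP}\otimes\rho^\vee)$ is zero. The same holds at $\dP_0$ for the three components other than $\kappa_0$.
\item[(ii)] If $r\in R_Q$ kills the image of $\kappa_0$ in $H^1(F_{\dP_0},(\cM/\cM^+)\otimes\delta)$, then $r$ maps to zero in $R_Q^\ord$.
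\end{itemize}
\end{prop}
\begin{proof}
(i) By \eqref{e:nonanom} there are no non-zero unramified classes, so we may restrict to $K$ or to $K(\zeta)$. By Poincar\'e duality, the linear forms on $\cM_{I_\dP}$ are given by inertia invariant classes $c\in H^1(\overline X_1,k(-1))[\psi^{-1}]$. These classes descend to $X_{1,K}$, and the image of $\kappa$ under such a form is computed by the cup product with $c$ in $H^3$.

For $\dP\neq\dP_0$ this product vanishes by the projection formula and Theorem \ref{t:CD}. At $\dP_0$, Lemma \ref{l:ord} shows that the dual of $\cM/\cM^+$ consists of classes coming from $H^1(\cY,k)$. For each of the three components, one of $a_s(x)$ and $b_{s'}(y)$ also comes from $H^1(\cY,k)$. So Lemma \ref{l:mult} applies.

(ii) We may assume that $r$ is a Hecke operator. By hypothesis $r\kappa_0$ comes from $H^1(F_{\dP_0},\cM^+\otimes\delta)$. The module $\cM^+(-1)\otimes\delta$ is unramified and has no Frobenius invariants. By Kummer theory, $r\kappa_0$ is therefore a sum, over $K$, of classes $u\cup c$ with $u\in W(k)^\times$. Its residue is zero, so Proposition \ref{p:rec} gives
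\begin{equation}\label{e:kill}
r\,\bU\Theta_Q(g_s,h_{s'})=0 .
\end{equation}
From \eqref{e:UV} and the relations $\bU g=\bV g$, $\bU h=\bV h$ we get
\[
4\bU(g_sh_{s'})=(\bU+ss')(gh)+(s\,g\cdot\bV h+s'\,\bV g\cdot h).
\]
The operator $\bU$ exchanges $g\cdot\bV h$ and $\bV g\cdot h$, so $\bU-ss'$ kills the last bracket. Thus
\[
4(\bU-ss')\bU(g_sh_{s'})=(\bU^2-1)(gh).
\]
The same identity holds for translates of $g$ and $h$. Hence \eqref{e:kill} implies $(\bU^2-1)\,r\,\Theta_Q(g,h)=0$ on $I$.

Now $\Theta_Q(g,h)\vartheta$ belongs to $H^0(I,\Omega^1)[\psi]_\dm$. By Lemma \ref{l:ord}, the eigenvalues of $\bU$ on this space are among $\alpha_{\dP_0}^{\pm1}$, so $\bU^2-1$ is injective on it. We conclude by Lemma \ref{l:faithful}.
\end{proof}

\subsection{An annihilator for Selmer groups}
The module $\cM$ need not be ordinary at $\dP\neq\dP_0$. We correct this with an ideal which does not depend on $Q$.

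The character $\psi$ is non-trivial on $\T^1_\dP$. Hence the automorphic representations contributing to $\cM$ correspond at $\dP$ to depth zero supercuspidal representations of a fixed inertial type. By \cite{Sa}, after a Teichm\"uller twist their Galois representations are potentially Barsotti--Tate lifts of $V$ of a fixed tame type. Let $R_\dP/\mathfrak J_\dP$ be the special fibre of the lifting ring of this type. Then $\mathfrak J_\dP$ kills $\cM$. Define
\[
\dc_\dP=\{c\in R_\dP:\ c\,\mathfrak I_\dP\subset\mathfrak J_\dP\}.
\]

\begin{lemma}\label{l:c}
The ideal $\dc_\dP$ is not contained in $\mathfrak I_\dP$.
\end{lemma}
\begin{proof}
If $\mathfrak J_\dP\not\subset\mathfrak I_\dP$ this is clear. Otherwise $\mathfrak I_\dP$ is a minimal prime over $\mathfrak J_\dP$, since both quotients have dimension four. By \cite[Theorem 1.3]{CEGS}, the special fibres of tamely potentially Barsotti--Tate lifting rings are generically reduced. Fixing the determinant only removes a formal variable. So the two ideals agree after localization at $\mathfrak I_\dP$.
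\end{proof}

The ideals $\mathfrak I_\dP$, $\mathfrak J_\dP$ and $\dc_\dP$ are invariant under change of framing. So for any deformation $V_A$ we have a well defined ideal $\dc A=\prod_{\dP\neq\dP_0}\dc_\dP A$.

For an Artinian local $R_Q^\ord$-algebra $A$, let $\Sel_Q(V_A\otimes\rho)$ be the group of classes unramified outside $S$, $Q$ and $p$ which lie in $H^1(F_\dP,V_A^+\otimes\rho)$ at every $\dP\mid p$.

\begin{thm}\label{t:ann}
For all $Q$ and $A$, the ideal $\dc A$ annihilates $\loc_{\dP_0}\Sel_Q(V_A\otimes\rho)$.
\end{thm}
\begin{proof}
Put $R=R_Q^\ord$ and let $c\in\dc R_Q$. Every $\mathfrak I_\dP$ kills $c\cM$. So $c\cM=V_R\otimes_RM$ for an $R$-module $M$. Consider the image of $\kappa$ under $c:\cM\to c\cM$.

By \eqref{e:nonanom}, the group $H^1(F_{\dP_0},V_R^-\otimes\delta)$ is free of rank one over $R$, and its formation commutes with $\otimes_RM$. After the choice of a basis, the singular part of $c\kappa_0$ is thus an element $m\in M$. By Proposition \ref{p:kappa}(ii), any $r\in R$ with $rm=0$ satisfies $rc=0$. So there is a map $Rm\to R$ sending $m$ to $c$. It extends to $M$, because $R=k[\Delta_Q]$ is self-injective.

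Applying this extension, we get a class $\kappa'\in H^1(F,V_R\otimes\rho^\vee)$. By Proposition \ref{p:kappa}(i), its image in $\bigoplus_\dP H^1(F_\dP,V_R^-\otimes\rho^\vee)$ is $c$ times a generator of the component at $\dP_0$ and $e_s\otimes e'_{s'}$.

Pair $\kappa'$ with $e\in\Sel_Q(V_A\otimes\rho)$. The local cohomology vanishes at $S\cup Q$, and $V_A^+$ is isotropic. So only the place $\dP_0$ contributes to the reciprocity law. By local duality, $c$ kills the component of $\loc_{\dP_0}e$ at $e_s\otimes e'_{s'}$. Now let $s$ and $s'$ vary.
\end{proof}

\section{Selmer groups}\label{s:selmer}

\subsection{Deformations of a Selmer class}
In this subsection the coefficient field is $\F_p$. Let $\sigma$ be an irreducible constituent of $\rho$ and put $W=V\otimes\sigma$. It is absolutely irreducible. Since $\sigma$ is orthogonal, it carries a perfect alternating pairing $\langle\ ,\ \rangle:W\times W\to\mu_p$. Suppose that $e$ is a cocycle representing a non-zero class in $\Sel_\emptyset(W)$.

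A deformation $V_A$ together with a cocycle $e_A$ in $V_A\otimes\sigma$ lifting $e$ is a homomorphism to a group of affine transformations. Such pairs are governed by the module
\[
\dg=W\oplus\ad^0V,\qquad \gamma(w,x)=(\gamma w-(\gamma x)e(\gamma),\ \gamma x).
\]
Define a symmetric map $b:W\times W\to\ad^0V(1)=\Hom(\ad^0V,\mu_p)$ by $b(w,y)(x)=\langle xw,y\rangle$. Its values span the target. The Tate dual of $\dg$ is
\[
\dg^*=\ad^0V(1)\oplus W,\qquad\gamma(z,y)=(\gamma z+b(e(\gamma),\gamma y),\ \gamma y).
\]
A direct check shows that $\xi_0=(\tfrac12b(e,e),e)$ is a cocycle with values in $\dg^*$.

\begin{lemma}\label{l:cheb}
Let $m\geq1$, and let $\xi\in H^1(F,\dg^*)$ be a class which is not a multiple of $\xi_0$. There is a Taylor--Wiles prime $\ell$ with $N\ell\equiv1\pmod{p^m}$ and $\loc_\ell\xi\neq0$.
\end{lemma}
\begin{proof}
Put $L=H(V,\mu_{p^m})$. By Hypothesis \ref{hyp}(iii), $\Gal(L/F)$ has central elements which fix $H$ and act on $V$ by any given scalar. Hence it has no cohomology in $W$ or in $\ad^0V(1)$, and for these modules restriction to $G_L$ is injective.

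Write $\xi=(z,y)$. We claim that, after changing $\xi$ by a coboundary, there is a subgroup $N\subset G_L$ on which $e$ and $y$ vanish, and such that $z(N)=\ad^0V(1)$.

Suppose first that the class of $y$ is not a multiple of $e$. Then $(e,y):G_L\to W^2$ is surjective. For $\gamma,\gamma'\in G_L$ the cocycle relation gives
\[
z([\gamma,\gamma'])=b(e(\gamma),y(\gamma'))-b(e(\gamma'),y(\gamma)).
\]
These values span $\ad^0V(1)$, so we take for $N$ the commutator subgroup.

Otherwise $\xi=c\xi_0+(z',0)$ with $0\neq z'\in H^1(F,\ad^0V(1))$. The modules $W$ and $\ad^0V(1)$ are irreducible and not isomorphic. So $(e,z'):G_L\to W\oplus\ad^0V(1)$ is surjective, and we take for $N$ the kernel of $e$. This proves the claim.

Choose $\gamma\in G_{H(\mu_{p^m})}$ with eigenvalues $2^{\pm1}$ on $V$. Since $\gamma-1$ is invertible on $W$,
\[
\dg^*/(\gamma-1)\dg^*=\ad^0V(1)/(\gamma-1)\ad^0V(1)\neq0 .
\]
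For some $\nu\in N$, the element $\xi(\nu\gamma)=z(\nu)+\xi(\gamma)$ is non-zero in this quotient. The Chebotarev theorem applied to $\nu\gamma$ gives $\ell$.

The same argument applies to any non-zero class in $H^1(F,\ad^0V(1))$, with $N=G_L$ and without reference to $e$. This is the case used in Lemma \ref{l:RT}.
\end{proof}

\begin{prop}\label{p:lift}
Let $A=\F_p[t]/(t^n)$. For each $\dP\mid p$, let $V_{A,\dP}$ be an ordinary deformation of $V|_{G_{F_\dP}}$, and let $e_\dP\in H^1(F_\dP,V_{A,\dP}^+\otimes\sigma)$ lift $\loc_\dP e$. Then there are a set $Q$ of Taylor--Wiles primes and a global pair $(V_A,e_A)$ lifting $(V,e)$, unramified outside $S$, $Q$ and $p$, whose restriction to each $\dP\mid p$ is isomorphic to $(V_{A,\dP},e_\dP)$.
\end{prop}
\begin{proof}
Take $p^m\geq n$. By Lemma \ref{l:cheb}, we can choose a set $Q$ of Taylor--Wiles primes with $N\ell\equiv1\pmod{p^m}$ and with the following property: every class in $H^1(F,\dg^*)$ which is unramified outside $S$ and $p$, and trivial at $Q$, is a multiple of $\xi_0$.

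To deal with $\xi_0$ we use one more prime, which will disappear at the end. Choose $\dr\notin S\cup Q$, prime to $p$, with $\loc_\dr e\neq0$. Choose $y\in H^1(F_\dr,W)$ with $\langle y,\loc_\dr e\rangle\neq0$. Its image in $H^1(F_\dr,\dg)$ pairs non-trivially with $\xi_0$. Let $\Sigma$ consist of $S$, $Q$, $\dr$ and the primes above $p$, and define local conditions for $\dg$ by
\[
L_\dP=0\ \ (\dP\mid p),\qquad L_u=H^1(F_u,\dg)\ \ (u\in S\cup Q),\qquad L_\dr=H^1_{\rm ur}(F_\dr,\dg)+\F_p\,y .
\]
By construction the dual Selmer group is zero. By Poitou--Tate duality,
\begin{equation}\label{e:PT}
H^2(G_{F,\Sigma},\dg)\hookrightarrow\bigoplus_{u\in\Sigma}H^2(F_u,\dg),\qquad
H^1(G_{F,\Sigma},\dg)\twoheadrightarrow\bigoplus_{u\in\Sigma}H^1(F_u,\dg)/L_u .
\end{equation}

Suppose that the required pair has been constructed modulo $t^j$, with $1\leq j<n$. It lifts modulo $t^{j+1}$ locally at every place of $\Sigma$. Above $p$ we have the prescribed lifts, and at $\dr$ there is an unramified one. At $S\cup Q$ the cocycle is a coboundary, so only the representation needs to be lifted. At $S$ this is possible by Hypothesis \ref{hyp}(iv). At $Q$ it is a sum of two characters, and these lift because $p^m$ kills $1+tA$.

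By \eqref{e:PT} there is a global lift $(V',e')$. We can adjust it so that it has the prescribed restrictions above $p$, and so that at $\dr$ it differs from an unramified lift by $c\,t^jy$, for some $c\in\F_p$. In particular $V'$ is unramified at $\dr$.

Now apply the reciprocity law to $e'\cup e'$. The local invariants vanish above $p$ by isotropy, and at $S\cup Q$ because the cohomology vanishes. The pairing on $H^1$ is symmetric, so the invariant at $\dr$ is $2c\,t^j\langle y,\loc_\dr e\rangle$. Hence $c=0$, and $(V',e')$ is unramified at $\dr$. This completes the induction.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $p$ satisfy Hypothesis \ref{hyp}. We show that $\Sel_\emptyset(V\otimes\rho)=0$. If not, there are $\sigma$ and $e$ as in the previous subsection.

For $\dP\neq\dP_0$, Lemma \ref{l:c} gives $c_\dP\in\dc_\dP$ with non-zero image in the power series ring $R_\dP/\mathfrak I_\dP$. Choose an ordinary lift over $\F_p[[t]]$ at which $c_\dP$ does not vanish. At $\dP_0$ choose any ordinary lift over $\F_p[[t]]$.

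By \eqref{e:nonanom}, the groups $H^1(F_\dP,V^+_{\F_p[[t]]}\otimes\sigma)$ are free of rank $\dim\sigma$ and surject onto $H^1(F_\dP,V^+\otimes\sigma)$. So we can choose lifts $e_\dP$ of $\loc_\dP e$ with $e_{\dP_0}\neq0$. For large $n$,
\[
\Big(\prod_{\dP\neq\dP_0}c_\dP\Big)\,e_{\dP_0}\not\equiv0\pmod{t^n}.
\]
Proposition \ref{p:lift} globalizes these data modulo $t^n$. After extending scalars to $k$, we obtain a class in $\Sel_Q(V_A\otimes\rho)$ whose localization at $\dP_0$ is not killed by $\dc A$. This contradicts Theorem \ref{t:ann}.

Since $p\nmid[H:F]$, the group $(\Sel_p(E/H)\otimes\rho)^{\Gal(H/F)}$ embeds in $H^1(F,V\otimes\rho)$. Its elements are unramified outside $S$ and $p$. At $\dP\mid p$ their images in $H^1(F_\dP,V^-\otimes\rho)$ are unramified, hence zero by \eqref{e:nonanom}. So this group is contained in $\Sel_\emptyset(V\otimes\rho)=0$. As $\rho$ is self-dual, this is the assertion on Selmer groups. The other assertions follow from the descent sequence.
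\end{proof}

\begin{proof}[Proof of Corollary \ref{c:quintic}]
The four-dimensional irreducible representation $\rho$ of $A_5$ is the tensor product of its two projective representations of dimension two. By Tate's lifting theorem $\rho=\rho_1\otimes\rho_2$, with $\det\rho_1\cdot\det\rho_2=1$. The $\rho_i$ are totally odd because no complex conjugation is trivial in $A_5$. We have $L(E/L,s)=L(E,s)L(E,\rho,s)$, and both factors are holomorphic at $s=1$, so neither vanishes. Theorem \ref{t:main} shows that $E(L)$ and $E(F)$ have the same rank. Finally $L(E,1)\neq0$ implies that $E(F)$ is finite \cite{Lo,Ne}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ring}]
Let $\iota$ generate $\Gal(L/F)$. By Tate's theorem there is a finite order character $\xi_2$ of $G_L$ with $\xi_2/\xi_2^\iota=\eta/\eta'$. Put $\xi_1=\eta/\xi_2$, so that $\xi_1/\xi_1^\iota=\eta\eta'$. By our hypotheses the representations $\rho_i={\rm Ind}_L^F\xi_i$ are irreducible and totally odd, with inverse determinants. Their tensor product is ${\rm Ind}_L^F\eta\oplus{\rm Ind}_L^F\eta'$, and Theorem \ref{t:main} applies.
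\end{proof}

\end{document}
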